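\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Hedgehogs and entropy]{Hedgehogs and entropy for holomorphic germs with several neutral eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-hyperbolic fixed point of a holomorphic diffeomorphism in $\C^n$ is joined to the boundary of any neighborhood by a completely invariant continuum, unless the map has positive entropy in that neighborhood. We prove this without any assumption of partial hyperbolicity. We then show that with two neutral eigenvalues such a continuum can fail to exist, even for arbitrarily small balls. Thus P\'erez-Marco's theorem does not extend to neutral germs of $(\C^2,0)$.
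\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

P\'erez-Marco \cite{PM} proved that a neutral fixed point of a holomorphic germ of $(\C,0)$ is joined to the boundary of every small Jordan neighborhood by a completely invariant continuum. These continua are called hedgehogs. Firsova, Lyubich, Radu and Tanase \cite{FLRT} constructed them for germs of $(\C^2,0)$ with one neutral and one attracting eigenvalue, in balls on which the map is partially hyperbolic. Lyubich, Radu and Tanase \cite{LRT} then reduced the center dynamics of any germ of $(\C^n,0)$ with exactly one neutral eigenvalue to dimension one, by a quasiconformal conjugacy. Both papers need a center manifold of real dimension two. In any dimension, Rib\'on \cite[Corollary 4]{Ri} obtained non-trivial invariant continua for germs all of whose orbits are finite.

In this paper we allow any number of neutral eigenvalues. For a compact set $K$, let $\Inv(f,K)$ be the set of points whose full orbit is defined and stays in $K$. This set is \emph{isolated} if it lies in $\inte K$. If $B$ is a bounded open neighborhood of the fixed point $0$, let $\HH(f,B)$ be the connected component of $\Inv(f,\overline B)$ containing $0$. It is the largest completely invariant continuum in $\overline B$ through $0$.

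\begin{thmx}\label{thm:A}
Let $B\subset\C^n$ be a bounded open set containing $0$, and let $f$ be holomorphic and injective near $\overline B$, with $f(0)=0$. Suppose that $Df_0$ has an eigenvalue of modulus one. Then at least one of the following holds:
\begin{itemize}
\item[a)] $\HH(f,B)\cap\partial B\neq\emptyset$.
\item[b)] Every neighborhood of $\HH(f,B)$ contains an isolated invariant subset of $B$ with positive topological entropy and infinitely many periodic orbits.
\end{itemize}
\end{thmx}

So a hedgehog reaches $\partial B$ if $f$ has zero entropy in $B$, or has finitely many cycles in $B$, or is the time-one map of a holomorphic vector field. The entropy vanishes in the settings of \cite{PM,FLRT,LRT}, so Theorem \ref{thm:A} contains their existence results (see Section \ref{sec:proofs}).

Alternative b) is needed for large $B$, as one sees from a H\'enon map and a ball containing all its bounded orbits. The natural question is whether a) always holds when $B$ is small. Our second theorem answers it negatively. In the Banach space of bounded holomorphic maps from the unit ball of $\C^2$ to $\C^2$ that fix $0$, consider the closed subsets
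\begin{align*}
\mathcal D&=\{f: Df_0=\operatorname{diag}(\lambda_1,\lambda_2),\ |\lambda_1|=|\lambda_2|=1\},\\
\mathcal J&=\{f: Df_0=\lambda\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right),\ |\lambda|=1\}.
\end{align*}

\begin{thmx}\label{thm:B}
There are dense $G_\delta$ sets $\mathcal D'\subset\mathcal D$ and $\mathcal J'\subset\mathcal J$ such that:
\begin{itemize}
\item[a)] For $f\in\mathcal D'$ there are arbitrarily small neighborhoods $B$ of $0$, homeomorphic to open balls, with $\HH(f,B)\cap\partial B=\emptyset$.
\item[b)] For $f\in\mathcal J'$ there are arbitrarily small Euclidean balls $B$ centered at $0$ with $\HH(f,B)\cap\partial B=\emptyset$.
\end{itemize}
\end{thmx}

By Theorem \ref{thm:A}, these germs have positive entropy and infinitely many cycles in every neighborhood of $0$. The product of a germ in $\mathcal J'$ with $z\mapsto z/2$ is dissipative and partially hyperbolic near $0\in\C^3$, and the conclusion of \cite{FLRT} fails for it. The restriction to one neutral eigenvalue in that paper is therefore necessary. We do not decide whether $\HH(f,B)$ can be a single point, or whether the domains in a) can be chosen round.

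Indices of iterates were used to rule out isolated invariant sets in the plane by Le Calvez and Yoccoz \cite{LY} and by Franks \cite{Fr}. For Theorem \ref{thm:A} we combine this idea with the positivity of holomorphic indices and Yomdin's volume estimate.

For Theorem \ref{thm:B} we perturb a resonant germ, as in parabolic implosion (see \cite{BSU}). At a small scale the perturbed map follows a flow with an invariant disk, whose boundary passes through poles of the flow. An orbit that passes near a pole receives a kick, caused by the exponentially small splitting of two parabolic curves. Such splitting is known from Lazutkin's work and from \cite{GS}, and the description by kicks is analogous to the separatrix map of Hamiltonian dynamics \cite{Ch}. We show that an invariant continuum through $0$ can carry only negligible kicks. This keeps it away from the poles, and hence from $\partial B$.

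\section{Isolated invariant sets}\label{sec:isolated}

In this section $f$ is holomorphic and injective near a compact set $K\subset\C^n$, and $S=\Inv(f,K)$ is isolated. The fixed points of $f^k$ in $S$ form a compact analytic set, so they are finite in number. Let $\nu_k(f)$ be their number with multiplicity, which is the fixed point index of $f^k$ on $S$. We use three known results.

\begin{itemize}
\item[(I)] The Lefschetz zeta function of an isolated invariant set is rational (\cite{Mr}; see also \cite{Fr,HRS}). Thus $\nu_k(f)=\sum_j m_j\zeta_j^k$, a finite sum with $m_j\in\Z\setminus\{0\}$ and distinct $\zeta_j\in\C^*$.
\item[(II)] If a point is an isolated fixed point of every iterate of a $C^1$ map, the indices of the iterates at this point are bounded \cite{SS}.
\item[(III)] Let $G$ be a $C^\infty$ self-map of a compact manifold, and let $\gamma>0$. There is $\varepsilon>0$ such that, for every $C^\infty$ disk $\Delta$, the image under $G^k$ of the part of $\Delta$ in any $(k,\varepsilon)$-Bowen ball has volume at most $C_\Delta e^{\gamma k}$, counted with multiplicity \cite{Yo}.
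\end{itemize}

By compactness, there is $r>0$ such that every periodic $r$-pseudo-orbit in $K$ lies in $\inte K$. Hence the holomorphic map
\[
\Phi_k:(\inte K)^k\to(\C^n)^k,\qquad \Phi_k\big((z_i)_{i\in\Z/k}\big)=\big(z_{i+1}-f(z_i)\big)_{i\in\Z/k},
\]
is proper over the product of $k$ balls of radius $r$. Its degree there is $\nu_k(f)$. By Rouch\'e's theorem, $\nu_k(g)=\nu_k(f)$ for all $k$ when $g$ is close to $f$ on $K$.

\begin{lemma}\label{lem:unbounded}
If $S$ contains a non-hyperbolic fixed point, then $\nu_k(f)$ is unbounded.
\end{lemma}
\begin{proof}
Let the fixed point be $0$ and let $k$ be a large prime. Adding a small linear map to $f$, we get a map $g$ such that $Dg_0$ has a simple eigenvalue $\lambda$ that is a primitive $k$th root of unity, and no other eigenvalue is a $k$th root of unity. The map $\Phi_k$ of $g$ commutes with the cyclic shift. Its differential at $0$ has one-dimensional kernel and cokernel, on which the shift acts by $\lambda$. Lyapunov--Schmidt reduction gives one equation $\varphi(\zeta)=0$, with $\varphi(\lambda\zeta)=\lambda\varphi(\zeta)$ and $\varphi'(0)=0$. So $0$ has multiplicity at least $k+1$ (compare \cite{Z}). All other multiplicities are positive, so $\nu_k(f)=\nu_k(g)>k$.
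\end{proof}

\begin{lemma}\label{lem:entropy}
We have $\limsup\frac1k\log\nu_k(f)\leq h_{\rm top}(f|_S)$.
\end{lemma}
\begin{proof}
Let $V_k=\{z: f^i(z)\in K \text{ for } 0\leq i<k\}$. Solving $\Phi_k=(0,\dots,0,w)$, we see that $z-f^k(z)$ takes almost every value $w$ with $\|w\|<r$ at $\nu_k(f)$ points of $V_k$. So $\nu_k(f)$ is at most a constant times the volume of the graph of $f^k$ over $V_k$.

Extend $f$ smoothly from a neighborhood of $K$ to a sphere, and apply (III) to $\mathrm{id}\times f$ and the diagonal. We get $\nu_k(f)\leq Ce^{\gamma k}r_k$, where $r_k$ is the largest cardinality of a $(k,\varepsilon)$-separated subset of $V_k$. Every limit of the empirical measures of such sets is invariant and supported in $K$, hence in $S$. By Misiurewicz's argument \cite[Lemma 4.5.2]{KH}, one of these limits has entropy at least $\limsup\frac1k\log r_k$. Now let $\gamma\to0$.
\end{proof}

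\begin{thm}\label{thm:isolated}
An isolated invariant set that contains a non-hyperbolic fixed point has positive entropy and infinitely many periodic orbits.
\end{thm}
\begin{proof}
By Lemma \ref{lem:unbounded} and (I), some $|\zeta_j|>1$. Therefore $\limsup\frac1k\log\nu_k(f)>0$, and Lemma \ref{lem:entropy} applies. The second claim follows from Lemma \ref{lem:unbounded} and (II).
\end{proof}

\section{Resonant germs and their unfoldings}\label{sec:resonant}

Fix integers $q\geq1$ and $m\geq q+6$. Let $N=qm-1$, let $\lambda$ be a primitive $N$th root of unity, and put
\[
\Lambda=\operatorname{diag}(\lambda^q,\lambda),\qquad \alpha=\frac{q+1}N,\qquad \alpha'=\frac{m+1}N,\qquad \rho=1+\alpha+\alpha'.
\]
Then $\alpha<\alpha'$ and $\rho=(m+1)\alpha=(q+1)\alpha'$. Moreover $1<\rho<2$ if $q\geq2$, and $2<\rho<3$ if $q=1$.

If $q\geq2$, take $g\in\mathcal D$ with $Dg_0=\Lambda$. If $q=1$, take $g\in\mathcal J$ with eigenvalue $\lambda$. We study
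\[
f_\delta=\operatorname{diag}(e^{iq\delta/N},e^{i\delta/N})\circ g,\qquad F_\delta=f_\delta^N .
\]
Remove the monomials that do not commute with $\Lambda$, up to a high order, and take the logarithm in the group of jets. This gives local coordinates $(x,y)$, which are polynomials with diagonal linear part, and a $\Lambda$-invariant polynomial vector field $X_\delta$. Both are holomorphic in $\delta$, and
\begin{equation}\label{eq:nf}
f_\delta=\Lambda\circ\exp(X_\delta/N)+O\big(\|(x,y)\|^{100/\alpha}\big).
\end{equation}

A monomial field $x^iy^j\,x\partial_x$ or $x^iy^j\,y\partial_y$ is $\Lambda$-invariant exactly when $(i,j)=k(-1,q)+l(m,-1)$ with $k,l\in\Z$. Its \emph{weight} $i\alpha+j\alpha'$ is then $k+l$. Holomorphic monomials have $k,l\geq0$, apart from $x\partial_y$ when $q=1$, which does not occur in $X_\delta$. Adding to $g$ small multiples of $(y^q,0)$, if $q\geq2$, and of $(0,x^m)$, we make both coefficients of weight one non-zero. After a diagonal rescaling,
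\begin{equation}\label{eq:X}
X_\delta=i(\delta qx+y^q)\partial_x+i(\delta y+x^m)\partial_y+(\text{terms of integer weight}\geq2).
\end{equation}

\subsection*{The model flow}
For $\delta>0$ consider the \emph{rescaled coordinates} $(\delta^{-\alpha}x,\delta^{-\alpha'}y)$. In them $X_\delta=i\delta Z_\delta$, and as $\delta\to0$,
\[
Z_\delta\to Z_0=(qx+y^q)\partial_x+(y+x^m)\partial_y .
\]
The origin is a source of $Z_\delta$. Give $x$ and $y$ the degrees $q$ and $1$. The monomials of $Z_\delta$ other than $qx\partial_x$, $y^q\partial_x$ and $y\partial_y$ then have positive degree. By the Poincar\'e--Dulac theorem, $Z_\delta$ is conjugate to $(qa+b^q)\partial_a+b\partial_b$ by a map $L_\delta$ that is tangent to the identity, commutes with $\Lambda$, and is continuous in $\delta\geq0$. This map extends injectively to the basin $\Omega_\delta$ of $0$ for the backward real flow of $Z_\delta$. In the coordinates $(a,b)$, the flow of $iZ_\delta$ is
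\begin{equation}\label{eq:flow}
\phi_t(a,b)=\big(e^{iqt}(a+itb^q),\ e^{it}b\big).
\end{equation}

\begin{lemma}\label{lem:disk}
There is $a_0>0$ such that $L_0(\Omega_0)$ contains every point $(a,0)$ with $|a|\leq a_0$ and $a^N\neq a_0^N$. As $a\uparrow a_0$, both coordinates of $(x,y)=L_0^{-1}(a,0)$ tend to $+\infty$, and $V/U\to1$, where $U=x^{m+1}/(m+1)$ and $V=y^{q+1}/(q+1)$.
\end{lemma}
\begin{proof}
We have $qa\,x'(a)=qx+y^q$ and $qa\,y'(a)=y+x^m$. It follows that $x=a(1+c_1a^N+\cdots)$ and $y=a^m(c_2+c_3a^N+\cdots)$, with non-negative coefficients and $c_1,c_2,c_3>0$.

On a positive trajectory of $Z_0$, the derivative of $xy$ is at least $x^{m+1}+y^{q+1}$. This dominates a power of $xy$ with exponent larger than one. So the trajectory blows up at a finite value $a_0$, which by Pringsheim's theorem is the radius of convergence. Since $\dot U=q(m+1)U+x^my^q$ and $\dot V=(q+1)V+x^my^q$, both $U$ and $V$ are asymptotic to $\int x^my^q$ at the blow-up.

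If $|\omega|=1$ and $\omega^N\neq1$, there is $c<1$ such that $|x(\omega a)|\leq x(ca)$ and $|y(\omega a)|\leq y(ca)$ at $a=a_0/2$. By comparison these inequalities persist up to $a=a_0$. Hence $(\omega a_0,0)\in L_0(\Omega_0)$.
\end{proof}

\subsection*{Coordinates at a pole}
In the unscaled coordinates put $v=V/U-1$ and $\xi=icx^{-1/\alpha}$, with $c>0$ chosen so that $iy^q\partial_x\xi=1$ when $v=0$. We take the branches for which $x,y>0$ when $\xi\in i\R_+$ and $v=0$. Since the weights in \eqref{eq:X} are integers, along $X_\delta$ we have
\[
\dot\xi=1+O(|v|+|\xi|^{-1}+|\delta\xi|),\qquad \xi\frac{dv}{d\xi}=\rho v+\Upsilon(\xi^{-1},\delta\xi,v),
\]
where $\Upsilon$ is holomorphic near $0$ and $\Upsilon(0,0,v)=0$.

The operator $\xi\,d/d\xi-\rho$ multiplies $\xi^{-j}(\delta\xi)^k$ by $k-j-\rho$, and $\rho\notin\Z$. The contraction principle, in the algebra of absolutely convergent series on a small bidisk, therefore gives a solution $v_*(\xi^{-1},\delta\xi)$ with $v_*(0,0)=0$. Other solutions satisfy
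\[
\xi\frac{d}{d\xi}\log(v-v_*)=\rho+O(|\xi|^{-1}+|\delta\xi|).
\]

Fix a small $\theta>0$. Let $\Pi_\delta(\sigma,E)$ be the point reached from $\xi=i/\theta$, $v=v_*+\theta^{-\rho}E$ by following $X_\delta$ for the complex time $\sigma-i/\theta$. Integrating along an arc and a radial segment, we see that $\Pi_\delta$ is holomorphic in $(\sigma,E,\delta)$ on
\[
2/\theta<|\sigma|<\theta/|\delta|,\qquad |\arg(-i\sigma)|<3\pi/2,\qquad |E|<\theta|\sigma|^{-\rho},
\]
and that
\begin{equation}\label{eq:chart}
\begin{gathered}
\xi=\sigma(1+O(\theta)),\qquad v-v_*=E(-i\sigma)^\rho(1+O(\theta)),\\
\xi-\sigma=O\big(\log|\sigma|+|\delta\sigma^2|+|E\sigma^{\rho+1}|\big).
\end{gathered}
\end{equation}
These estimates hold on a larger domain of the same shape. By Cauchy's inequalities and Rouch\'e's theorem, $(\sigma,E)$ and $(\xi,v)$ determine each other. In the chart $\Pi_\delta$ we have $X_\delta=\partial_\sigma$.

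From now on $\delta$ tends to $0$ along a positive sequence for which the maps $(t,\hat E)\mapsto\Pi_\delta(t/\delta,\delta^\rho\hat E)$ converge in rescaled coordinates. Such a sequence exists by \eqref{eq:chart}. The trajectory of Lemma \ref{lem:disk} ends in the limit chart, where it is given by $\hat E=\hat E_*$ and $t\in i\R_+$.

Let $\theta_1$ be small, $|t|<\theta_1$, and $\hat E$ close to $\hat E_*$. The backward flow of $Z_\delta$ moves $t$ upwards. If $\dist(t,-i\R_+)>3\delta/\theta$, it carries the point into a compact part of $\Omega_0$. So the point lies in $\Omega_\delta$, and its image under $L_\delta$ has the form
\begin{equation}\label{eq:box}
\phi_t\big(p_\delta(\hat E)\big),\qquad\text{where } p_\delta\to p_0\ \text{ and }\ p_0(\hat E_*)=(a_0,0).
\end{equation}
The curve $p_0$ is transverse to the flow, so $b$ is a coordinate on it and on $p_\delta$. We call $\Lambda^jp_\delta$, $j\in\Z/N$, the \emph{polar curves}. Their images under $\phi_t$, $t\in\C$, $|t|<\theta_1$, fill $N$ disjoint \emph{flow boxes}, in which we use the coordinates $\sigma=t/\delta$ and $E=\delta^\rho\hat E$.

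\section{Passing a pole}\label{sec:pole}

By \eqref{eq:nf} and \eqref{eq:chart},
\begin{equation}\label{eq:step}
f_\delta\big(\Lambda^j\Pi_\delta(\sigma,E)\big)=\Lambda^{j+1}\Pi_\delta\big((\sigma+1/N,E)+O(|\sigma|^{-50})\big).
\end{equation}
So in the chart $\Pi_\delta$ we have $F_\delta(\sigma,E)=(\sigma+1,E)+A(\sigma,E,\delta)$, with $A=O(|\sigma|^{-50})$.

Write $E=E_0+w$, and let $\tilde A$ be the Taylor polynomial of $A$ of degree $9$ in the parameters $(E_0,\delta)$. It is defined for all large $|\sigma|$ and $|w|<\frac14\theta|\sigma|^{-\rho}$. By Cauchy's inequalities, $\tilde A$ and its first derivatives are $O(|\sigma|^{-20})$. In the flow box we have $E_0=O(\delta^\rho)$ and $|\delta\sigma|<\theta_1$, and there
\begin{equation}\label{eq:taylor}
A-\tilde A=O(\delta^{10}|\sigma|^{-20}).
\end{equation}
Put $\tilde F(\sigma,w)=(\sigma+1,w)+\tilde A$. For large $R$ let
\[
S^\pm=\{\pm\Re\sigma>R\}\cup\{\Im\sigma\pm\tfrac1{100}\Re\sigma>R\}.
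\]
For $E_0=\delta=0$, the graphs in the next lemma are parabolic curves of $g^N$, as in \cite{Ha,GS}.

\begin{lemma}\label{lem:graphs}
The map $\tilde F^{\pm1}$ has an invariant graph $w=w^\pm(\sigma,E_0,\delta)=O(|\sigma|^{-19})$ over $S^\pm$, holomorphic in all variables. There is a constant $c(g)$ such that
\[
w^--w^+=(c(g)+o(1))\,e^{2\pi i\sigma}
\]
as $\Im\sigma\to+\infty$ and $(E_0,\delta)\to0$, with $\Re\sigma$ bounded.
\end{lemma}
\begin{proof}
The equations
\begin{equation}\label{eq:gamma}
\gamma^+(\tau)=(\tau,0)-\sum_{n\geq0}\tilde A(\gamma^+(\tau+n)),\quad
\gamma^-(\tau)=(\tau,0)+\sum_{n\geq1}\tilde A(\gamma^-(\tau-n))
\end{equation}
define contractions on the spaces of holomorphic maps with $\|\gamma^\pm(\tau)-(\tau,0)\|\leq|\tau|^{-10}$ on $S^\pm$. Their solutions are $(\tau,0)+O(|\tau|^{-19})$ and satisfy $\tilde F(\gamma^\pm(\tau))=\gamma^\pm(\tau+1)$. This gives the graphs, after a slight increase of $R$.

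Let $D(\tau)$ be the value of $w-w^+(\sigma)$ at $\gamma^-(\tau)$. Since the graph of $w^+$ is invariant, $D(\tau+1)=e^{\psi(\tau)}D(\tau)$, where $\psi=O(|\tau|^{-19})$ is holomorphic on a vertical half-strip. For $0<\Re\tau<1$ put
\[
\ell(\tau)=\int_{i(R+1)}^{i\infty}\frac{\psi(\zeta)\,d\zeta}{e^{2\pi i(\zeta-\tau)}-1}.
\]
By the residue theorem, the continuation of $\ell$ satisfies $\ell(\tau+1)-\ell(\tau)=\psi(\tau)$ for $\Im\tau\geq R+2$. Moreover $\ell\to0$ uniformly as $\Im\tau\to\infty$. Hence
\begin{equation}\label{eq:Theta}
D(\tau)=e^{\ell(\tau)}\,\Theta(e^{2\pi i\tau}),
\end{equation}
where $\Theta$ is holomorphic and bounded on the disk of radius $e^{-2\pi(R+2)}$, vanishes at $0$, and is holomorphic in the parameters. Let $c(g)$ be $\Theta'(0)$ for $E_0=\delta=0$.
\end{proof}

\begin{lemma}\label{lem:split}
After an arbitrarily small polynomial perturbation of $g$ that does not change \eqref{eq:nf}, we have $c(g)\neq0$.
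\end{lemma}
\begin{proof}
We use a Melnikov sum. Take $k$ large with $\lambda^{qk-1}=e^{-2\pi i/N}$, which is possible because $\lambda^q$ is primitive. Put $h=\alpha k/2\pi$ and $g_\mu=g+(0,\mu x^k)$, where $x$ is the first normalizing coordinate. Suppose that $c(g_\mu)=0$ for all small $\mu$.

Recall that $|x|^k$ is proportional to $|\xi|^{-2\pi h}$. Define $\mu_0$ by $\mu_0|x|^k=1$ for $|\xi|=0.47h$. For $|\mu|\leq\mu_0$ and $|\sigma|\geq0.49h$, the perturbation is $O(|\sigma|^{-100})$, uniformly in $k$. So the proof of Lemma \ref{lem:graphs} applies to these $\mu$, with $R=h/2$ and uniform constants. By analyticity $\Theta'(0)=0$ for all of them. Then \eqref{eq:Theta} gives $|D(ih)|\leq Ce^{-2\pi h}$, and therefore
\begin{equation}\label{eq:upper}
|\partial_\mu D(ih)|\leq Ce^{-2\pi h}/\mu_0\qquad\text{at }\mu=0 .
\end{equation}

We now compute this derivative from \eqref{eq:gamma}. The derivatives of $A$ and the slopes of the graphs are $O(|\sigma|^{-19})$, while the perturbation moves $\sigma$ at most $|\sigma|^4$ times as much as it moves $E$. Hence $\partial_\mu D(ih)=\sum_{n\in\Z}\Delta_n+o(\sum|\Delta_n|)$, where $\Delta_n$ is the variation of $E$ in the step of $g$ that starts near $\sigma_n=ih+n/N$. By \eqref{eq:step}, up to a constant factor,
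\[
\Delta_n=\lambda^{n(qk-1)}\,x(\sigma_n)^k\,\frac{\partial E}{\partial y}(\sigma_n)\,(1+o(1)).
\]
Here $|\partial E/\partial y|\asymp|\sigma|^{\alpha'-\rho}$, which dominates $\partial E/\partial x$. For $|n|\leq h^{0.6}$ this factor is constant up to $1+o(1)$, and \eqref{eq:chart} together with $d\xi/d\sigma=1+O(1/\sigma)$ gives
\[
x(\sigma_n)^k=x(\sigma_0)^k\exp\Big(\frac{2\pi in}N-\frac{\pi n^2}{N^2h}+o(1)\Big).
\]
The remaining terms are negligible. By the choice of $k$, the main terms have the same argument up to $o(1)$. So $|\partial_\mu D(ih)|\geq h^{-C}(0.47)^{2\pi h}/\mu_0$. This contradicts \eqref{eq:upper}, since $0.47>1/e$.
\end{proof}

We assume from now on that $c(g)\neq0$. By \eqref{eq:step}, the corresponding constants at the other poles are also non-zero.

Choose constants $\theta_1\gg\theta_2\gg\beta\gg\eta>0$, each small in terms of the previous ones. Below, implied constants do not depend on $\beta$, $\eta$ or $\delta$, and $o(1)$ refers to $\delta\to0$. Define $s$ by
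\[
e^{-2\pi s}=\eta\,\delta^\rho .
\]
The \emph{slit of width $r$} in a flow box is the set $\{\dist(\sigma,-i\R_+)<r\}$. Let
\[
Q(r)=\{|a|\leq a_0+\theta_2,\ |b|\leq\beta\}\setminus(\text{the $N$ slits of width } r).
\]
In a flow box $\phi_\delta$ acts by $\sigma\mapsto\sigma+1$. An orbit that crosses the strip $|\Re\sigma|\leq2$ above the slit makes a \emph{passage}, whose \emph{height} is $\Im\sigma$. Let $b^-$ and $b^+$ be the $b$-coordinates of the points of the polar curve that have the same $E$ as the orbit before and after the passage. The \emph{kick} of the passage is $\kappa=b^+-b^-$.

\begin{prop}\label{prop:model}
For small $\delta$ there is a topological chart $\Psi_\delta$ with $\Psi_\delta(0)=0$, whose image has diameter $O(s^{-\alpha})$. It is defined on the union of $\{|a|<a_0+2\theta_2,\ |b|<2\beta\}$ and the flow boxes over $|b|<2\beta$, minus the closed slits of width $s/3$. In this chart:
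\begin{itemize}
\item[a)] Outside the flow boxes, $F_\delta=\phi_\delta+O(\delta^{10})$.
\item[b)] Along an orbit $(\sigma_n,E_n)$ in a flow box, $\sigma_n-n$ varies by $o(1)$. On each side of the strip $|\Re\sigma|\leq2$, $E_n$ varies by $O(\delta^{10})$.
\item[c)] A passage of height at least $s$ at the $j$th pole has kick
\begin{equation}\label{eq:kick}
\kappa=\delta^{-\rho}\,(c_j+O(\beta))\,e^{2\pi i\sigma}+O(\delta^7),\qquad c_j\neq0 .
\end{equation}
In particular $\kappa=O(\eta)$.
\end{itemize}
\end{prop}
\begin{proof}
By Lemma \ref{lem:disk} and \eqref{eq:box}, $L_\delta^{-1}$ is defined on this domain. After undoing the rescaling, it equals $\Pi_\delta$ on the first flow box. We replace it there by
\[
\Psi_\delta(\sigma,E)=\Pi_\delta\big(\sigma,\ E+\chi^-w^-(\sigma,E,\delta)+\chi^+w^+(\sigma,E,\delta)\big),
\]
and likewise on the other boxes. Here $\chi^\pm(\sigma)\geq0$ are cut-off functions that vanish for $\pm\Re\sigma\leq-1$ and for $|\sigma|\geq2\delta^{-2/3}$, with $\chi^-+\chi^+=1$ for $|\sigma|\leq\delta^{-2/3}$. The correction is injective in $E$, because $\partial_Ew^\pm=o(1)$.

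In rescaled coordinates the modified part of the image tends to infinity, so it can meet only the images of flow boxes. To prove that $\Psi_\delta$ is injective, suppose then that a point has two representations $\Lambda^j\Pi_\delta(\sigma,E)$ outside the slits. The point determines $v$, and it determines $\xi$ through $y^q/x$. If the two arguments of $\xi$ agree, so do the representations. Otherwise the two values of $\sigma$ lie on opposite sides of the slit. But their difference is constant along the leaf of $X_\delta$, and following the leaf down to $|\xi|=3/\theta$ shows that it is bounded. This is impossible, as $s\to\infty$.

Part a) follows from \eqref{eq:nf}. Part b) follows from \eqref{eq:step}, \eqref{eq:taylor} and the invariance of the graphs, since $w^\pm=O(\delta^{12})$ for $|\sigma|\geq\delta^{-2/3}$. At a passage, the values $E^\pm$ of $E$ on the two sides satisfy
\[
E^++w^+(\sigma,E^+,\delta)=E^-+w^-(\sigma,E^-,\delta)+O(\delta^{10}).
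\]
By Lemma \ref{lem:graphs}, $E^+-E^-=(c(g)+o(1))e^{2\pi i\sigma}+O(\delta^{10})$. This gives c).
\end{proof}

\section{Invariant continua in the slit domain}\label{sec:continua}

We now work in the chart $\Psi_\delta$. An orbit or half-orbit of $F_\delta$ is \emph{confined} if it stays in $Q(s/2)$ and all its passages have height at least $s$. Over a bounded flow time $t=n\delta$, a confined orbit follows $\phi_t$, up to boundedly many kicks and an error $o(1)$. Proposition \ref{prop:model}, and hence all that follows, is symmetric under reversal of time.

\begin{lemma}\label{lem:inside}
A point with a confined half-orbit has $|b|<\beta/2$ and $|a|<a_0+\theta_2/2$.
\end{lemma}
\begin{proof}
If $|b|\geq\beta/2$, then by \eqref{eq:flow} the flow reaches $|a|=a_0+2\theta_2$ in a time that depends only on $\beta$. Kicks of size $O(\eta)$ cannot keep the orbit in $Q(s/2)$. If $|a|\geq a_0+\theta_2/2$, the orbit runs into a slit within one turn.
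\end{proof}

Let $\PP$ be the union of the limit polar curves $\Lambda^jp_0$, over a small disk in $b$.

\begin{lemma}\label{lem:twist}
For real $t\neq0$, the curves $\phi_t(\PP)$ and $\PP$ have no open piece in common.
\end{lemma}
\begin{proof}
The components of $\PP$ are graphs $a=a(b)$, and they all have the same coefficient of $b^q$. By \eqref{eq:flow}, $\phi_t$ adds $it$ to this coefficient.
\end{proof}

We shall often use the boundary bumping theorem: every component of a proper closed subset of a continuum meets the relative boundary of that subset.

\begin{thm}\label{thm:nokick}
Let $C_\delta\ni0$ be a completely $F_\delta$-invariant continuum all of whose orbits are confined. Then the kicks on $C_\delta$ tend to $0$ uniformly as $\delta\to0$. In particular, for small $\delta$ all passages in $C_\delta$ have height greater than $s+3$.
\end{thm}
\begin{proof}
Call a non-degenerate continuum \emph{outgoing} if it lies in $\phi_t(\PP)$ for some $t>0$ and is a Hausdorff limit of subcontinua $\Gamma_\delta\subset C_\delta$, along some subsequence. Define \emph{incoming} continua in the same way, with $t<0$. By boundary bumping in $\Gamma_\delta$, each point of an outgoing continuum lies in arbitrarily small outgoing subcontinua.

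\smallskip
\emph{Step 1.} Suppose that points $z_\delta\in C_\delta$ make passages with $|\kappa|\geq c>0$. By Lemma \ref{lem:inside} and boundary bumping, $z_\delta$ lies in a subcontinuum of the flow box on which the maximum of $|\sigma-\sigma(z_\delta)|$ is $1/4$. By \eqref{eq:kick}, $\kappa$ varies on it by an amount bounded away from $0$. Hence so does $b^+$ or $b^-$. The images of these subcontinua shortly after or shortly before the passage then converge to an outgoing or an incoming continuum.

By symmetry, it suffices to show that there is no outgoing continuum. Suppose there is one, and let $\beta_*>0$ be the supremum of $|b|$ over all of them.

\smallskip
\emph{Step 2.} Let $z\notin\PP$ lie on an outgoing continuum, with $b(z)\neq0$. As long as $\phi_t(z)$ avoids $\PP$, it also lies on outgoing continua, because the kicks of nearby orbits tend to $0$. Suppose that it first meets $\PP$ at time $t_0$, and put $t_1=t_0+\theta_1/2$. We claim that, for every $\varepsilon>0$, some point of an outgoing continuum lies within
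\begin{equation}\label{eq:jump}
C\max\big(\varepsilon,\ \beta_*-|b(z)|\big)
\end{equation}
of $\phi_{t_1}(z)$.

Take a very small outgoing continuum $\Gamma=\lim\Gamma_\delta$ through $z$. On the complex curve that contains $\Gamma$, the complex time $T$ needed to reach $\PP$ is a holomorphic function with $T(z)=t_0$. It is not constant, by Lemma \ref{lem:twist}. If $T$ is not real at some point of $\Gamma$, then the flow line of this point misses the pole, and the claim follows. The claim is also clear if the kicks of $\Gamma_\delta$ at this pole tend to $0$ uniformly.

In the remaining case $T$ is real and non-constant on $\Gamma$. So, on an iterate of $\Gamma_\delta$ lying in the flow box, $\Re\sigma$ ranges over an interval whose length tends to infinity. Also $|\kappa|\geq c$ somewhere on $\Gamma_\delta$, for a constant $c\in(0,\varepsilon)$. If $|\kappa|=c$ at some point, call this point $z_\delta$. Otherwise $|\kappa|>c$ on all of $\Gamma_\delta$. By \eqref{eq:kick}, $\kappa$ then winds many times around $0$, and we choose $z_\delta$ with $\kappa/b^->0$.

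Apply the construction of Step 1 to $z_\delta$ inside $\Gamma_\delta$. On the resulting subcontinua $\delta\sigma$ varies by $o(1)$. Their limit before the passage is therefore a connected subset of a level set of $T$, that is, a point. So $b^-$ is constant in the limit, and it is $b^+$ that varies. We obtain an outgoing continuum through the limit of the images of $z_\delta$.

For the first choice of $z_\delta$ the kick is less than $\varepsilon$. For the second choice we have $|b^-|+|\kappa|=|b^+|\leq\beta_*$ in the limit. Since the flow preserves $|b|$, the claim is proved.

\smallskip
\emph{Step 3.} Start at a point $z\notin\PP$ of an outgoing continuum with $|b(z)|>\beta_*-\varepsilon$. By \eqref{eq:flow}, $\phi_t(z)$ reaches $|a|=a_0+2\theta_2$ in a time bounded in terms of $\beta_*$. During this time we need to apply Step 2 only a bounded number $n$ of times. By induction, all the jumps \eqref{eq:jump} are $O(C^n\varepsilon)$. For small $\varepsilon$ we arrive at a point of an outgoing continuum with $|a|>a_0+\theta_2$. This contradicts $C_\delta\subset Q(s/2)$.
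\end{proof}

\section{Orbits that cross a slit}\label{sec:slit}

A round ball also contains orbits that pass below a pole, through the slit. This section shows that such orbits cannot be connected to the origin. Here $q=1$, so $\rho>2$. We fix $d$ with $1/\rho<d<1/2$, before choosing $\beta$. By \eqref{eq:kick}, kicks are $o(\delta)$ at heights above $(1+d)s-1$, and $O(\delta^7)$ at heights above $10s$.

An orbit is \emph{entering} if it comes out of a slit with $\Im\sigma=h_0\leq-(1-\beta)s$ and is confined from then on. We number its passages $1,2,\dots$, and denote their heights and flow times by $h_j$ and $t_j$. These are read at $\Re\sigma=0$ by interpolation, so they vary continuously with the orbit. Up to $o(1)$, the value of $\sigma$ in \eqref{eq:kick} is $-t_j/\delta+ih_j$ modulo $1$.

\begin{prop}\label{prop:entering}
For small $\delta$, the time $t_1$ varies by less than $8$ on any continuum of entering orbits on which it is continuous.
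\end{prop}

We first describe the flight that follows the first passage. Put $J=b/a$ and $T_0=2\pi/N$. After a linear change of $(a,b)$ that commutes with $\phi_t$, the polar curves are $a=\omega\,\mathsf a(J)$, with $\omega^N=1$ and $\mathsf a(J)=1+O(J^2)$. By \eqref{eq:flow}, the complex time from a polar curve to the next one, or from the previous one, is $T_0(1-J)+O(J^2)$.

For a passage, let $k$ be $T_0/\delta$ times the change of $J$ along the polar curve. Compared with the flow, the kick raises the next height by $\Im k+O(\beta|k|)+o(1)$. It lowers the backward extrapolation of the previous height by the same amount, up to the same error. By \eqref{eq:kick}, $\arg k=\mathrm{const}-2\pi t_j/\delta+O(\beta)$, unless $k=o(1)$. We call $t_j$ \emph{upward} or \emph{downward} if the main term is $\pi/2$ or $-\pi/2$. Each kind of time recurs with period $\delta$.

Extend the orbit after the first passage backwards by the flow, to a virtual previous passage of height $h_1-u$. Likewise, extend the orbit before passage $j$ forwards by the flow, to a virtual next passage of height $h_j-u_j$. If $t_1$ is upward, or if $h_1\geq(1+d)s$, then
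\begin{equation}\label{eq:u}
u\geq h_1-h_0-o(1)\geq(2-2\beta)s .
\end{equation}

\begin{lemma}\label{lem:flight}
Suppose that $u\geq s/2$. Then there is a first passage $p>1$ with $h_p<(1+d)s$. Put
\[
t=t_p-t_1,\qquad G=\frac{T_0|b|^2}{2\delta}(t+T_0),\qquad M=\frac{T_0(h_1-h_p)}t,
\]
where $b$ is taken after the first passage. Up to errors $O(\beta(G+|M|)+1)$,
\begin{equation}\label{eq:GM}
u=G-M,\qquad u_p=G+M .
\end{equation}
If $\omega$ is the root of unity that takes the pole of passage $1$ to that of passage $p$, then
\begin{equation}\label{eq:Gstar}
G=(1+O(\beta))\,G_*(t),\qquad G_*(t)=\frac{T_0(t+T_0)\,|\omega e^{-it}-1|^2}{2\delta t^2}.
\end{equation}
\end{lemma}
\begin{proof}
The assumption gives $|b|\geq c\delta s$, so $\delta=o(|b|)$. Follow the orbit from the first passage for as long as the moduli of the later kicks add up to at most $\delta$. Let $(\tilde a,\tilde b)=e^{-i\tau}(a,b)$ at flow time $\tau$. For $\tau'-\tau\geq T_0/2$, Proposition \ref{prop:model} gives
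\begin{equation}\label{eq:line}
\tilde a(\tau')-\tilde a(\tau)=i(\tau'-\tau)(\tilde b+O(\delta)),
\end{equation}
with $\tilde b$ constant. The orbit is confined, so this stretch lasts a time $O(1/|b|)$. Hence, for some constant $t_c$,
\[
\frac{|a(\tau')|^2-|a(\tau)|^2}{\tau'-\tau}=|b|^2(\tau+\tau'-2t_c)+O(\delta).
\]
At a passage with $\delta h=O(\beta)$, $|a|^2$ is a smooth function of $\delta h$ and $J$, with partial derivatives $-2+O(\beta)$ and $O(\beta)$. Between two such passages $i$ and $j$, actual or virtual, $J$ changes by $O(|b|^2(t_j-t_i)+\delta)$. Put $\mathsf g=T_0|b|^2/2\delta$ and $M_{ij}=T_0(h_i-h_j)/(t_j-t_i)$. We get
\begin{equation}\label{eq:parabola}
(1+O(\beta))\,M_{ij}=\mathsf g\,\big(t_i+t_j-2t_c+O(\beta)\big)+O(1).
\end{equation}
Note that $\delta h_1=O(\beta)$, because $h_0<0$.

The virtual passages are at time distance $T_0+O(\beta)$ from the actual ones. So \eqref{eq:parabola} gives \eqref{eq:GM}, with $p$ replaced by any passage $j>1$ of the stretch that has $h_j\leq10s$. If also $t_j-t_1\geq100T_0$, then $M_{1j}\geq-0.09s$, and so $u_j\geq s/4$. Heights stay above $s$, so the stretch contains only boundedly many passages with $h_j\leq10s$. The kicks at heights at least $(1+d)s$ therefore add up to $o(\delta)$. Since the stretch must end, the passage $p$ exists and belongs to it. This proves \eqref{eq:GM}.

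We have $M\geq-(d+O(\beta))s$ and $d<1/2$, so $G\geq cs$. If $h_1\geq(1+d)s$, then $M\geq0$, and $h_1\leq u$ by \eqref{eq:u}. In all cases $\delta(h_1+h_p)=O(\delta G)=O(|b|^2t)$. Now \eqref{eq:line} gives $|\omega e^{-it}-1|=t|b|(1+O(\beta))$, which is \eqref{eq:Gstar}.
\end{proof}

\begin{lemma}\label{lem:rigid}
Suppose that $u\geq s/2$ and $G\geq3s/2$. Then:
\begin{itemize}
\item[a)] $u\geq0.9s$.
\item[b)] $h_j>(1+d)s+1$ for $1<j<p$.
\item[c)] $h_p<(1+d)s-1$, and $t_p$ is at distance at least $\delta/10$ from the downward times.
\end{itemize}
\end{lemma}
\begin{proof}
If $h_1\geq(1+d)s$, then a) follows from \eqref{eq:u}. Otherwise $M\leq(d+O(\beta))s$, and a) follows from \eqref{eq:GM}.

If b) fails for some $j$, then $M_{jp}$ and $-M_{1j}$ are both at most $(d+O(\beta))s$. By \eqref{eq:parabola}, $\mathsf gt\leq(2d+O(\beta))s$. As $t\geq2T_0-O(\beta)$, we get $G\leq(3d+O(\beta))s<3s/2$, a contradiction.

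Finally, \eqref{eq:GM} gives $h_p-u_p\leq(1+2d-\frac32+O(\beta))s\leq s/2$. The actual next height is at least $s$, so the kick at $p$ satisfies $\Im k+O(\beta|k|)\geq s/3$. This implies c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entering}]
Put $\varepsilon=(1/2-d)/4$. By \eqref{eq:u} and Lemma \ref{lem:flight}, an orbit with upward $t_1$ satisfies
\begin{equation}\label{eq:large}
G_*(t_p-t_1)\geq(2-d-O(\beta))s\geq(\tfrac32+3\varepsilon)s .
\end{equation}
Where $G_*\geq s$ and $t\geq T_0/2$, we have $|\omega e^{-it}-1|\geq\sqrt\delta$. There, a change of $t$ by $O(\delta)$ changes $G_*$ by a factor $1+o(1)$.

Suppose that $t_1$ varies by at least $8$. Choose an orbit $z$ with upward $t_1$, and let $\omega$ and $t^*=t_p$ be its data. Let $I$ be the component of
\[
\{\tau: G_*(t^*-\tau)\geq(\tfrac32+\varepsilon)s\}
\]
that contains $t_1(z)$. Because of the zeros of $G_*$, its length is at most $2\pi+T_0<8$. So the component $\Gamma$ of $z$ in the set $\{t_1\in I\}$ reaches an endpoint of $I$.

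Consider the orbits in $\Gamma$ that have $u\geq s/2$, the same $\omega$ as $z$, and $t_p$ between the same two consecutive downward times as $t^*$. By \eqref{eq:Gstar}, they have $G\geq3s/2$. By the strict inequalities of Lemma \ref{lem:rigid}, they form an open and closed subset of $\Gamma$, and hence all of $\Gamma$. But $\Gamma$ contains an orbit whose time $t_1$ is upward and within $\delta$ of an endpoint of $I$. For this orbit $G_*(t_p-t_1)\leq(\frac32+2\varepsilon)s$, contrary to \eqref{eq:large}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $\HH=\HH(f,B)$ lies in $B$, and let $W\subset B$ be a neighborhood of $\HH$. Since $\HH$ is a component of the compact set $\Inv(f,\overline B)$, this set has an open and closed subset $Y$ with $\HH\subset Y\subset W$. Take a compact neighborhood $K\subset W$ of $Y$ that meets $\Inv(f,\overline B)$ only in $Y$. Then $0\in\Inv(f,K)\subset Y\subset\inte K$, and Theorem \ref{thm:isolated} gives b).
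\end{proof}

We can now justify the special cases listed in the introduction. If $f$ is the time-one map of a vector field, then an isolated fixed point of $f^k$ is a zero of the field. It is therefore fixed by $f$, and b) is impossible. In the settings of \cite{PM,FLRT,LRT}, the set $\Inv(f,\overline B)$ lies in a locally invariant $C^1$ surface, whose tangent planes along this set are complex lines \cite{LRT}. The two Lyapunov exponents of an ergodic measure along the surface are thus equal. Ruelle's inequality \cite{Ru}, applied to $f$ and to $f^{-1}$, shows that the entropy is zero.

\begin{prop}\label{prop:main}
Let $g$ be as in Sections \ref{sec:resonant} and \ref{sec:pole}. For small $\delta$ in our sequence there is a neighborhood $B$ of $0$, homeomorphic to an open ball and of diameter $o(1)$, with $\HH(f_\delta,B)\cap\partial B=\emptyset$. If $q=1$, one can take for $B$ a Euclidean ball centered at $0$.
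\end{prop}
\begin{proof}
Let $B=\Psi_\delta(\inte Q(s+1))$. The set $\inte Q(s+1)$ is invariant under the contracting flow $\phi_{ir}$, $r\geq0$. So it is homeomorphic to an open star-shaped set, and hence to a ball. An orbit of $F_\delta$ in $\overline B$ cannot step over a slit, so it is confined. If it meets $\partial B$, then by Lemma \ref{lem:inside} it does so on the boundary of a slit. It then makes a passage of height at most $s+2$. By Theorem \ref{thm:nokick}, this does not happen in $\HH(f_\delta,B)$.

\smallskip
Now let $q=1$. In the original coordinates, $\|\Lambda^j\Pi_\delta(\sigma,E)\|\asymp|\sigma|^{-\alpha}$. Let $B$ be the ball centered at $0$ of radius
\[
\max\{\|\Lambda^j\Pi_\delta(\sigma,0)\|:\ j\in\Z/N,\ \Im\sigma=s+1\}.
\]
By \eqref{eq:chart}, the holomorphic maps $\zeta\mapsto s^\alpha\Lambda^j\Pi_\delta(s\zeta,0)$ converge, with their derivatives, to $(c\lambda^j(-i\zeta)^{-\alpha},0)$, where $c\neq0$. So for $|\sigma|\asymp s$ the logarithm of the norm has gradient $-\alpha\nabla\log|\sigma|+o(1/s)$. On an orbit that meets the image of $\Psi_\delta$ in this range, the second coordinate in the chart $\Pi_\delta$ is $O(s^{-10})$. This changes the norm by a factor $1+o(1/s)$. With \eqref{eq:step}, we conclude the following about orbits of $f_\delta$:
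\begin{itemize}
\item[(i)] A passage of height at most $s$ leaves $\overline B$, and so does an orbit that reaches $|\sigma|\leq(1-\beta/2)s$.
\item[(ii)] A confined orbit whose heights all exceed $s+2$ lies in $B$.
\end{itemize}

Put $\HH=\HH(f_\delta,B)$ and $K=\Psi_\delta(Q(s/2))$. If $\HH\subset K$, then the orbits in $\HH$ are confined, by (i). Theorem \ref{thm:nokick} and (ii) then give $\HH\subset B$, as required.

Suppose that $\HH\not\subset K$. We use a limit argument of the kind found in \cite{Ma}. Let $C_n$ be the component of $0$ in $\{z\in\HH: F_\delta^j(z)\in K\text{ for }|j|\leq n\}$. By boundary bumping, $F_\delta^j(C_n)$ meets $\partial K$ for some $|j|\leq n$. By symmetry we may assume that $j\leq0$ for infinitely many $n$. A Hausdorff limit of these sets is a continuum $C\subset\HH$ that contains $0$, meets $\partial K$, and has all its forward orbits confined.

By Lemma \ref{lem:inside} and (i), the backward orbit of a point of $C$ can reach $\partial K$ only on the right side of a slit. It then crosses the slit with $\Im\sigma\leq-(1-\beta)s$. So the points of $C$ whose backward orbits leave $K$ lie on entering orbits. They form a non-empty open subset of $C$ that does not contain $0$. On this subset $t_1$ is continuous, and it tends to $-\infty$ at the relative boundary. By boundary bumping, the subset contains a continuum on which $t_1$ varies by more than $8$. This contradicts Proposition \ref{prop:entering}.
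\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $r>0$, let $\mathcal O_r$ be the set of $f\in\mathcal D$ that admit a neighborhood $B$ as in a), of diameter less than $r$, with $f$ injective near $\overline B$. This set is open. Indeed, if $f_n\to f$ and $\HH(f_n,B)$ meets $\partial B$, then a Hausdorff limit of these sets is a completely $f$-invariant continuum joining $0$ to $\partial B$.

The pairs $(\lambda^q,\lambda)$ of Section \ref{sec:resonant} with $q\geq2$ are dense in the torus: first take $q$ large, and then $m$ large. By Lemma \ref{lem:split}, the maps $g$ to which Proposition \ref{prop:main} applies are therefore dense in $\mathcal D$. Since $f_\delta\in\mathcal D$ and $f_\delta\to g$, the set $\mathcal O_r$ is dense. By Baire's theorem, $\mathcal D'=\bigcap_n\mathcal O_{1/n}$ is a dense $G_\delta$. The proof of b) is the same, with $q=1$ and Euclidean balls.
\end{proof}

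\end{document}
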